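\documentclass[a4paper,11pt]{article}

\usepackage{a4wide}
\usepackage{amsthm,amsmath,amssymb}

\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\OF{{\mathcal O}}
\def\BB{{\mathcal B}}
\def\Hom{{\rm Hom}}
\def\GL{{\rm GL}}
\def\Ad{{\rm Ad}}
\def\ad{{\rm ad}}
\def\val{{\rm val}}
\def\Rep{{\rm Rep}}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fj{\mathfrak j}
\def\fk{\mathfrak k}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\ft{\mathfrak t}
\def\fv{\mathfrak v}
\def\pf{\noindent{\it Proof : }}
\def\epf{\hfill$\Box$\medskip}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{Test vectors for Gross--Prasad periods :\\ the case of stable wild parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Throughout, $F$ is a $p$-adic field, $\OF$ is its valuation ring, $\fp=(\varpi)$
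is the maximal ideal and $e_F$ is the absolute ramification index.
Take a quaternion algebra $B$ over $F$, split or not, and irreducible smooth
representations $V_1,V_2,V_3$ of $B^\times$ whose central characters have product $1$.
Prasad \cite{P} showed that an invariant linear form $\ell$ on
$V_1\otimes V_2\otimes V_3$ is unique up to a scalar. A {\it test vector} is a vector on
which $\ell$ does not vanish. Gross and Prasad \cite{GP} proposed to look for one on
a line singled out by an open compact subgroup. The first answers involve the new
vectors $v_i\in V_i$.

\begin{theo} {\rm (Prasad \cite{P}, Gross--Prasad \cite{GP}, Dimitrov--Nyssen \cite{DN1})}
Suppose that $B$ is split, the $V_i$ are infinite dimensional and $\ell\neq0$.
\begin{itemize}
\item If the $V_i$ are all unramified, or all unramified twists of the Steinberg
representation, then $\ell(v_1\otimes v_2\otimes v_3)\neq0$.
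\item If only $V_3$ is ramified, with conductor $n$, then
$\ell({\rm diag}(\varpi^{-n},1)v_1\otimes v_2\otimes v_3)\neq0$.
\end{itemize}
\end{theo}

Dimitrov and Nyssen deal with two principal series in \cite{DN1}, and with most triples
having a non-supercuspidal member in \cite{DN2}. Hu, Michel and Nelson \cite{HMN} obtain
quantitative results with translates of new vectors when the conductor of the triple
product drops.

The same question arises for all the pairs of Gan, Gross and Prasad \cite{GGP}, where a test
vector is needed to make the Ichino--Ikeda formula \cite{II} explicit. In rank one,
Hu and Nelson \cite{HN1} replaced new vectors by vectors coming from types. In higher
rank, Marshall \cite{Ma} and Hu--Nelson \cite{HN2} adapted the orbit method of Nelson and
Venkatesh \cite{NV} to $\GL_{n+1}(F)\times\GL_n(F)$, assuming that the conductor does not
drop and under a parity condition. For principal series induced from characters $\chi_i$ and
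$\chi'_j$, all the $\chi_i/\chi'_j$ must have the same even conductor exponent, at least
as large as those of the $\chi_i$ and $\chi'_j$.

We construct a Gross--Prasad line in every rank, for unitary, orthogonal and general
linear groups and $p$ large. The representations are subject to one condition, called
stability. In the example above it only asks that no $\chi_i/\chi'_j$ be tame.
They need not be supercuspidal, principal series, generic or tempered. The line exists exactly when
$\ell$ does, and the local period on it can be computed exactly.

\medskip
The natural setting is the following. Let $G$ be a connected reductive $F$-group, $H$ a
connected closed subgroup and $\xi:H\to\mathbb G_a$ a homomorphism, possibly zero.
Fix a character $\psi$ of $F$ trivial on $\fp$ but not on $\OF$, and put
$\psi_H=\psi\circ\xi$. We {\it always assume} that
\begin{equation}\label{open}
\fg=\fh\oplus\fb\quad\text{for some Borel subalgebra $\fb$ over $\bar F$,}
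\end{equation}
and that $p>c_0\,e_F$, where $c_0$ depends only on the pair $(G,H)$ over $\bar F$ (see
\S\ref{largep}). Condition (\ref{open}) holds for trilinear forms, for Whittaker models and
for the Bessel models of \cite{GGP}.

Identify $\fg$ with its dual by an invariant form $\langle\,,\rangle$ and consider the affine space
$$A=\{\eta\in\fg\ :\ \langle\eta,Y\rangle=d\xi(Y)\ \text{ for all }Y\in\fh\}.$$
Let $\fc=\fg/\!/G=\ft/W_G$, and let $A_c$ be the fibre of $A$ over $c\in\fc$. A {\it wild
parameter} is a subset $\Omega$ of $\fc(\bar F)$ which contains an $F$-point and is the image
of a coset $\lambda+\ft(\bar\OF)$. For $\GL_n$ it is a list of eigenvalues, each taken modulo
$\bar\OF$. An element of $\fg$ {\it has parameter} $\Omega$ if its image in $\fc$ lies in $\Omega$.
The category of smooth complex representations of $G(F)$ is a product of subcategories
$\Rep_\Omega$ (\S\ref{blocks}), so every irreducible representation has a wild parameter.
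Following the terminology of \cite{NV}, we call $\Omega$ {\it stable} if $H(\bar F)$ acts
simply transitively on $A_c(\bar F)$ for every $c\in\Omega$.

For a character $\chi$ of an open compact subgroup, $e_\chi$ denotes the associated
idempotent. Our main result is the following.

\begin{theo}\label{main}
Let $\Omega$ be stable. If no element of $A(F)$ has parameter $\Omega$, then
$\Hom_{H(F)}(\pi,\psi_H)=0$ for all $\pi\in\Rep_\Omega$. Otherwise there are an open pro-$p$
subgroup $K$ of $G(F)$ and a character $\chi$ of $K$, equal to $\psi_H$ on $H(F)\cap K$, such
that for every $\pi\in\Rep_\Omega$ :
\begin{itemize}
\item[(i)] restriction to $e_\chi\pi$ is an isomorphism
$$\Hom_{H(F)}(\pi,\psi_H)\ \xrightarrow{\ \sim\ }\ \Hom_\C(e_\chi\pi,\C)\,;$$
\item[(ii)] $e_\chi\pi(h)e_\chi=0$ for all $h\in H(F)$ outside $K$. Hence, if $\pi$ is unitary and
$v\in e_\chi\pi$,
$$\int_{H(F)}(\pi(h)v,v)\,\psi_H(h)^{-1}dh={\rm vol}(H(F)\cap K)\,(v,v).$$
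\end{itemize}
Among the pure inner forms of $(G,H)$, indexed by $H^1(F,H)$, exactly one falls in the second case.
\end{theo}

The pair $(K,\chi)$ is built from an element $\eta\in A(F)$ of parameter $\Omega$ and a point $x$ of
the building. For $r>0$ let $\fg^{(r)}$ be the part of $\fg$ where the eigenvalues of
$\ad\,\eta$ have valuation $-r$, and let $\fg^{(0)}$ be the part where they are integral. In terms
of the Moy--Prasad filtration,
\begin{equation}\label{K}
K=\exp\Bigl(\fh\cap\bigoplus_r\fg^{(r)}_{x,r/2}\ +\ \bigoplus_r\fg^{(r)}_{x,r/2+}\Bigr),
\qquad\chi(\exp X)=\psi(\langle\eta,X\rangle).
\end{equation}
In general $x$ maximises a volume (Lemma \ref{exist}). In the classical cases it is a
centre of symmetry.

\begin{theo}\label{explicit}
In the second case of Theorem \ref{main}, suppose that $G$ has an $F$-automorphism $\sigma$, in the
outer class of the Chevalley involution, which preserves $H$ and changes $\xi$ into $-\xi$.
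Then there is $\eta\in A(F)$ of parameter $\Omega$ with $|\alpha(\eta)|\geq1$ for all roots $\alpha$.
For any such $\eta$ one can modify $\sigma$ by a unique element of $H(F)$ so that
$\sigma\eta=-\eta$. Then $\sigma$ has a unique fixed point $x$ in the apartment of the torus
centralising $\eta$, and the pair (\ref{K}) satisfies (i) and (ii).
\end{theo}

We now return to the original problem.

\begin{theo}\label{ggp}
Consider one of the following two situations.
\begin{itemize}
\item $G=G_{n+1}\times G_n$ is a pair of unitary, special orthogonal or general linear groups, and
$H=G_n$ is diagonal. The representation $\pi=\pi_1\boxtimes\pi_2^\vee$ is irreducible. The eigenvalues
$\lambda_i$ and $\mu_j$ attached to $\pi_1$ and $\pi_2$ satisfy $|\lambda_i-\mu_j|>1$ for all $i,j$.
(For an odd orthogonal group the forced eigenvalue $0$ is omitted.)
\item $G=(B^\times)^3/\mathbb G_m$, $H=B^\times/\mathbb G_m$ and $\pi=V_1\otimes V_2\otimes V_3$. The eight
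sums obtained by choosing one eigenvalue for each $V_i$ have absolute value $>1$.
\end{itemize}
Then the wild parameter $\Omega$ of $\pi$ is stable. On the pure inner form selected by $\Omega$, Theorem
\ref{explicit} applies, and $\pi$ has a non-zero $H(F)$-invariant linear form if and only if $\chi$ occurs in
$\pi$. In that case $e_\chi\pi$ is a line spanned by a test vector.

The same assertions hold for a character of a product of open compact subgroups of the factors, again
depending only on $\Omega$. The test vector is then a pure tensor.
\end{theo}

Formulas for $\eta$ and $x$ are given in \S\ref{examples}. The last assertion has a consequence for
branching laws: if $(\pi_1,\pi_2)$ and $(\pi'_1,\pi'_2)$ are distinguished pairs with the same stable
parameter, then $(\pi_1,\pi'_2)$ is distinguished too. By (ii), the local integral in the formula of
\cite{II} is a volume, which is the same for all these pairs.

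\bigskip
The Whittaker case is known. There every $\Omega$ is stable, by Kostant's theorem. Approximation
by open compact subgroups goes back to Rodier \cite{Ro} and M\oe glin--Waldspurger \cite{MW}.
Recently Ohara and Tsai \cite{OT} described the components of the Gelfand--Graev
representation in the blocks of Dat and Fintzen \cite{DF}, under weaker assumptions on $p$ than ours.
Theorem \ref{main} says that on stable blocks every period satisfying (\ref{open}) behaves in the
same way.

The reason is Lemma \ref{structure}. Stability prevents the reduction of $\fh$ from containing
semisimple elements, and a dimension count then forces it to be the nilradical of a Borel subalgebra
plus a Lagrangian. The groups we use are those of Yu \cite{Yu}. Their use in distinction problems is
due to Hakim and Murnaghan \cite{HM}, for symmetric subgroups. Comparing them along a segment of the
building is an idea of Moy--Prasad theory, see for instance \cite{De}.

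\bigskip
We prove nothing for small $p$, or for parameters which are not stable. The latter include
the depth zero pairs of \cite{GGP}, and the triples with $V_2=V_1^\vee$ and $V_3$ of depth zero.

\section{Background on tame types.}

\subsection{The assumption on $p$.}\label{largep}

Normalise $\val(F^\times)=\Z$ and let $\bar k$ be the residue field of $\bar F$. Let $\BB(G)$ be the
reduced building. For a twisted Levi subgroup $M$, let $\BB(M)\subset\BB(G)$ be the image of its
extended building. We fix a sufficiently divisible integer $D$, depending only on the root datum of $G$.
In particular every maximal torus splits over an extension whose ramification index divides $D/2$; a
further condition appears in Lemma \ref{exist}. Then we take $c_0$ so large that $p\nmid D|W_G|$ and the
following standard facts hold.

\begin{itemize}
\item[(P1)] The form $\langle\,,\rangle$ can be chosen so that the Moy--Prasad norms are self-dual \cite{AR}.
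\item[(P2)] Over any extension whose ramification index divides $D$, $\exp$ is a bijection from
topologically nilpotent to topologically unipotent elements, taking $\fg_{x,0+}$ to $G_{x,0+}$
\cite[Appendix B]{DR}.
\item[(P3)] Let $\bar M$ be a reductive group over $\bar k$ with the root datum of a Levi subgroup of $G$.
A Lie subalgebra of $\bar\fm$ consisting of nilpotent elements lies in the nilradical of a Borel
subalgebra \cite{LMT}. The adjoint quotient is an affine space, compatible with reduction modulo $p$.
If $f$ is a sum of non-zero vectors in all the negative simple root spaces, then $f+\bar\fb$ is a trivial
$\bar N$-torsor over $\bar\fm/\!/\bar M$ (Kostant; see \cite{AFV}).
\item[(P4)] If $S$ is a maximal torus of $G$ or of $H$, and $\Sigma$ is a set of weights of $S$ on $\fg$,
then $X^*(S)/\Z\Sigma$ has no $p$-torsion.
\end{itemize}

Let $\fa\subset\fg$ be a Lie $\OF$-lattice of topologically nilpotent elements. By Engel's theorem any
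$\dim G$ successive brackets send $\fa$ into $\varpi\fa$, which absorbs the denominators of the
Campbell--Hausdorff series. So $\exp\fa$ is an open pro-$p$ subgroup. It meets $H(F)$ in
$\exp(\fh\cap\fa)$. If $\langle\eta,[\fa,\fa]\rangle\subset\fp$, then
$\psi_\eta=\psi(\langle\eta,\log\,\cdot\,\rangle)$ is a character of $\exp\fa$. The same holds over the extensions in (P2).
We write $\fa^*=\{\delta:\langle\delta,\fa\rangle\subset\fp\}$.

We also use tame descent. If $E/F$ is tame and Galois, then Galois-stable $\OF_E$-lattices are cohomologically
trivial, and the building over $F$ is the fixed locus in the building over $E$.

\subsection{Norms and their reductions.}\label{norms}

Let $w$ be an additive norm with rational values on an $F$-vector space $U$. Extend it to
$U\otimes\bar F$ and let $\bar U=\{w\geq0\}/\{w>0\}$, a vector space over $\bar k$. A subspace $U'$
has an orthogonal basis which extends to one of $U$. This gives the following facts.
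\begin{itemize}
\item $\dim\bar U'=\dim U'$, and reduction commutes with taking annihilators.
\item A vector $u\in U$ with $w(u)\geq0$ reduces into $\bar U'$ if and only if $u\in U'+\{w>0\}$ over $F$.
\item A linear form on $U$ with non-negative dual norm kills $\bar U'$ if and only if it sends the $F$-points
of $U'\cap\{w\geq0\}$ into $\fp$.
\end{itemize}

\subsection{Data and their characters.}

Call an element of $\fg$ {\it bounded} if its image in $\fc$ is integral. A {\it datum} is a pair
$(\Gamma,x)$ as follows. The element $\Gamma\in\fg(F)$ is semisimple, and every root takes on it either the
value $0$ or a value of negative valuation. Its centraliser is denoted by $M$, and $x$ is a rational
point of $\BB(M)$. The parameter of the datum is that of $\Gamma$.

\begin{lemma}\label{jordan}
Every $\eta\in\fg(F)$ can be written $\Gamma+Z$, with $\Gamma$ as above and $Z\in\fm$ bounded. The group $M$
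depends only on $\eta$, and $\Gamma$ is unique up to a bounded central element of $\fm$. Two choices of
$\Gamma$ which are conjugate over $\bar F$ are equal. If $\Omega$ is the parameter of $\eta$, translation by
$\Gamma$ induces a Galois-equivariant bijection $(\fm/\!/M)(\bar\OF)\to\Omega$.
\end{lemma}

\pf Necessarily $\fm=\fg^{(0)}$. By (P4) this is a Levi subalgebra. Take for $\Gamma$ the central component of
$\eta$ in $\fm$. It remains to see that an element $u\in W_G$ with $u\Gamma-\Gamma\in\ft(\bar\OF)$ lies in $W_M$.
The average $\Gamma_0$ of the $u^i\Gamma$ is congruent to $\Gamma$ modulo $\ft(\bar\OF)$. As $u$ fixes
$\Gamma_0$, it is a product of reflections in roots vanishing on $\Gamma_0$, and these are roots of $M$. \epf

We denote the inverse bijection by $\kappa$, and we also apply $\kappa$ to elements of $\fg$ of parameter $\Omega$.

Fix a datum. Write $\fg=\fm\oplus\fv$, where $\fv=\bigoplus_{r>0}\fg^{(r)}$ is defined by $\ad\,\Gamma$. This
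decomposition is orthogonal for the depth $d_x$ at $x$. Define two mutually dual norms by
$$w=d_x-r/2,\qquad w^*=d_x+r/2\qquad\text{on }\fg^{(r)}.$$
Then $\ad\,\Gamma$ is an isometry from $(\fv,w)$ to $(\fv,w^*)$. Put
$$\fj^+=\{w>0\},\qquad\fj^0=\{w\geq0\},\qquad\fj=\fj^++(\fv\cap\fj^0),\qquad L=(\fj^+)^*=\{w^*\geq0\}.$$

If $[\fg^{(r)},\fg^{(r')}]$ has a component in $\fg^{(r'')}$, then the two largest of $r,r',r''$ are equal.
Put $\epsilon=1/D$, so that $r/2\geq\epsilon$ whenever $r>0$. It follows that
\begin{equation}\label{bracket}
w([X,Y])\geq w(X)+w(Y),\qquad w^*([X,\delta])\geq w(X)+w^*(\delta).
\end{equation}
The first inequality improves by $\epsilon$ if $X,Y\in\fv$. If $X\in\fv$, the second improves by $\epsilon$
on the $\fv$-component of $[X,\delta]$.

So $J=\exp\fj$ and $J^+=\exp\fj^+$ are groups, $\theta=\psi_\Gamma$ is a character of $J^+$, and $J$
preserves $w$ and $\Gamma+L$. The reduction of $(\fg,w)$ is a Lie algebra $\bar\fm\ltimes\bar\fv$, in which
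$\bar\fv$ is an abelian ideal. Here $\bar\fm$ is the Lie algebra of a reductive group $\bar M$ with the same
root datum as $M$. The form $\omega(X,Y)=\langle\Gamma,[X,Y]\rangle$ reduces to a symplectic form on $\bar\fv$.

\begin{lemma}\label{conj}
The following holds over any finite extension of $F$. Let $Z\in\fm_{x,0}$ and
$\delta=\delta_\fm+[\Gamma,X]\in L$, with $\delta_\fm\in\fm$, $X\in\fv$ and $w(X)\geq s\geq0$. Then
$\Gamma+Z+\delta$ is conjugate to $\Gamma+Z'$, where
$$Z'\in Z+\delta_\fm+\tfrac12[X,[\Gamma,X]]_\fm+\fm_{x,2s+}.$$
The conjugating element is a convergent product of exponentials of elements of $\fv\cap\fj^0$. In particular all
the elements of $\Gamma+L$ have the same parameter.
\end{lemma}

\pf As $X$ has depth at least $\epsilon>e_F/(p-1)$, its exponential converges. The operator $(\ad X)^2$ raises $w^*$
by at least $2s+\epsilon$, and this absorbs the denominators $n!$. So
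$$\Ad(\exp X)(\Gamma+Z+\delta)=\Gamma+Z+\delta_\fm+\tfrac12[X,[\Gamma,X]]_\fm+R,$$
with $w^*(R_\fv)\geq s+\epsilon$ and $w^*(R_\fm)\geq2s+\epsilon$. Repeat with $R_\fv$ in place of $\delta$, and pass to the limit. \epf

The datum is {\it centred at} $\eta$ if $\eta\in\Gamma+\fm_{x,0}$. By the lemma we may centre it at any
$\eta\in\Gamma+L$, on conjugating $\Gamma$ by $J$. This changes neither $w$, nor $\theta$, nor $\Gamma+L$. Since
$J\subset G_{x,0+}$, it does not change the subalgebra $\bar\fm$ of the reduction of $(\fg,d_x)$ either. We
denote by $\bar Z(\eta)\in\bar\fm$ the reduction of $\eta-\Gamma$ after centring. It is well defined by Lemma \ref{jordan}.

\subsection{The categories $\Rep_\Omega$.}\label{blocks}

By Fintzen's exhaustion theorem \cite[\S7]{Fi}, every irreducible smooth representation of $G(F)$ contains a
type of Kim and Yu \cite{KY}. It therefore contains the character $\prod\hat\phi_i$ of Yu's group $K_+$ attached
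to a point $x$, a twisted Levi sequence $G^0\subset\dots\subset G^d=G$ and generic characters $\phi_i$
of depths $r_i$.

By (P2), $\phi_i$ is given on $G^i_{x,0+}$ by a central element $\Gamma_i$ of $\fg^i$.
Put $\Gamma=\sum\Gamma_i$. Genericity says that a root of $G^{i+1}$ outside $G^i$ has valuation $-r_i$ on $\Gamma$.
So $M=G^0$ and $(K_+,\prod\hat\phi_i)=(J^+,\theta)$; compare \cite{KM}. We may move $x$ to a rational point
without changing $J^+$. Thus every non-zero smooth representation contains the character $\theta$ of some datum.

Suppose that the characters of two data satisfy $e_\theta e_{\theta'}\neq0$. Then
$\Gamma-\Gamma'\in(\fj^+\cap\fj'^+)^*=L+L'$, so the data have the same parameter by Lemma \ref{conj}. Let
$\pi_\Omega$ be the sum of the spaces $e_\theta\pi$ over all data of parameter $\Omega$. It follows that
$\pi=\bigoplus_\Omega\pi_\Omega$. We define $\Rep_\Omega$ by the condition $\pi=\pi_\Omega$. A finer decomposition is
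constructed in \cite{DF}.

\section{Going down to the residue field.}

From now on $\Omega$ is stable and all data have parameter $\Omega$. Let $\pi_H$ be the space of
$(H(F),\psi_H)$-coinvariants of $\pi$. Its dual is $\Hom_{H(F)}(\pi,\psi_H)$.

If $e_\theta\pi$ has non-zero image in $\pi_H$, then $\theta=\psi_H$ on $H(F)\cap J^+$. By duality this means that
$$C=A\cap(\Gamma+L)$$
has an $F$-point. So we consider data centred at some $\eta=\Gamma+Z\in A(F)$. For these,
$C=\eta+(\fh^\perp\cap L)$.

\subsection{The reduction of $\fh$.}

\begin{lemma}\label{structure}
There are a Borel subalgebra $\bar\fb$ of $\bar\fm$, with nilradical $\bar\fn$, and an $\bar\fn$-stable Lagrangian
$\Lambda\subset\bar\fv$ such that :
\begin{itemize}
\item[(a)] the reduction of $\fh$ for the norm $w$ is $\bar\fh=\bar\fn\oplus\Lambda$ ;
\item[(b)] $\bar Z\in\bar\fb+\sum_{\alpha\ \rm simple}\bar\fm_{-\alpha}$ ;
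\item[(c)] the reduction of $\fh^\perp$ for $w^*$ is $\bar\fb\oplus[\Gamma,\Lambda]$, and if $\delta\in L$ reduces into this
space, then $\bar Z(\eta+\delta)\in\bar Z+\bar\fb$.
\end{itemize}
\end{lemma}

\pf Let $\bar\fn$ be the projection of $\bar\fh$ to $\bar\fm$. It is a subalgebra. We first show that its elements
are nilpotent.

Suppose not. Then over some finite extension there is $Y\in\fh$, with $w(Y)\geq0$, whose image in $\bar\fm$ is not
nilpotent. This image is also the reduction of $Y$ for $d_x$. Hence $Y$ is bounded but not topologically
nilpotent. Its semisimple part $Y_s$ therefore lies in $X_*(S)\otimes\bar\OF$, for a maximal torus $S$ of $H$, and has
non-zero reduction.

Let $\Sigma$ be the set of weights $\alpha$ of $S$ on $\fg$ with $|\alpha(Y_s)|<1$. It does not span
$X^*(S)/p$. By (P4) there is a non-trivial cocharacter $\lambda$ of $S$ orthogonal to $\Sigma$.

The operator $\ad\,Y$ preserves the lattice $\fh^\perp\cap L$, and $[Y,\eta]$ lies in this lattice. Let $\Pi$ be the
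spectral projector of $\ad\,Y$ for the eigenvalues which are units. By Fitting's lemma $\Pi$ preserves the lattice,
and $\ad\,Y$ is an automorphism of $\Pi(\fh^\perp\cap L)$. Hence
$$\Pi\eta=(\ad\,Y)^{-1}\Pi[Y,\eta]\in\fh^\perp\cap L.$$
So $\eta-\Pi\eta$ is a point of $C$, and it has parameter $\Omega$. Its weights lie in $\Sigma$, so it is fixed by $\lambda$.
This contradicts stability.

By (P3), $\bar\fn$ lies in the nilradical of a Borel subalgebra. Next, $\langle\eta,[\fh,\fh]\rangle=0$. So $\bar\fh$ is
isotropic for the direct sum of the form $\langle\bar Z,[\,,]\rangle$ on $\bar\fm$ and of $\omega$ on $\bar\fv$. In
particular $\Lambda=\bar\fh\cap\bar\fv$ is isotropic. Therefore
$$\dim H=\dim\bar\fn+\dim\Lambda\leq\tfrac12(\dim M-{\rm rk}\,G)+\tfrac12(\dim G-\dim M).$$
By (\ref{open}) the two sides are equal. So $\bar\fn$ is the whole nilradical and $\Lambda$ is Lagrangian.

The projection of $\bar\fh$ to $\bar\fv$ is orthogonal to $\Lambda$, so it equals $\Lambda$. This proves (a), and $\Lambda$ is
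$\bar\fn$-stable because $\bar\fh$ is a subalgebra. Isotropy now gives $\langle\bar Z,[\bar\fn,\bar\fn]\rangle=0$, which is (b).

The first part of (c) is dual to (a). For the second, apply Lemma \ref{conj} with $s=0$. We have
$\bar\delta_\fm\in\bar\fb$ and $\bar X\in\Lambda$. The quadratic term pairs with $N\in\bar\fn$ to give
$\pm\frac12\omega(\bar X,[N,\bar X])=0$, so it lies in $\bar\fb$ too. \epf

\subsection{The group $K$.}

Put $\fk=(\fh\cap\fj^0)+\fj^+$. By Lemma \ref{structure} this Lie lattice consists of topologically nilpotent elements.
We have $\langle\eta,[\fk,\fk]\rangle\subset\fp$, since $\eta$ kills $[\fh,\fh]$ and $[\eta,\fj^0]\subset L$. So
$K=\exp\fk$ and $\chi=\psi_\eta$ are defined, and they are given by (\ref{K}). Moreover $K=(H(F)\cap K)J^+$, and $\chi$
restricts to $\psi_H$ and to $\theta$ on the two factors.

By Lemma \ref{structure} and \S\ref{norms}, we have $\fk=(\fk\cap\fm)\oplus(\fk\cap\fv)$, and $(\fk\cap\fj)/\fj^+$ is
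a Lagrangian in the finite symplectic space $\fj/\fj^+$.

\begin{lemma}\label{heis}
Let $\fk'\supset\fj^+$ be a Lie lattice with $\fk'=(\fk'\cap\fk)+(\fk'\cap\fj)$ and
$\langle\eta,[\fk',\fk']\rangle\subset\fp$. Let $e'$ be the idempotent of the character $\psi_\eta$ of $K'=\exp\fk'$. Then
$e_\chi e'e_\chi$ is a positive multiple of $e_\chi$. For every smooth $\pi$, the spaces $e_\theta\pi$,
$e_\chi\pi$ and $e'\pi$ have the same image in $\pi_H$.
\end{lemma}

\pf We have $K'=(K'\cap J)(K'\cap K)$. So $e_\chi e'e_\chi$ is the average of $\psi_\eta(a)^{-1}e_\chi ae_\chi$
over $a\in K'\cap J$. If $a\in K$, this term is $e_\chi$. If $a\notin K$, then $a$ normalises $K\cap J$ and changes the
restriction of $\chi$ to it, by the Lagrangian property. The term is then zero. Thus $e_\chi e'e_\chi=ce_\chi$ with $c>0$.

On $e_\theta\pi$ the operator $e_\chi$ is an average over $H(F)\cap K$ against $\psi_H^{-1}$. So it does not change
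images in $\pi_H$. Both $e_\chi\pi$ and $e'\pi$ lie in $e_\theta\pi$. Finally $v\in e_\chi\pi$ has the same image as
$c^{-1}e'v$. \epf

\subsection{Generic data.}

Call the datum {\it generic} if $\bar Z$ has a non-zero component on every negative simple root of $\bar\fb$. By Lemma
\ref{structure}(c) this does not depend on the point of $C$ at which the datum is centred. We shall use the following
property of generic data :
\begin{equation}\label{opposite}
\text{a parabolic subalgebra $\bar\fq$ meeting $\bar Z+\bar\fb$ contains a Borel subalgebra opposite to $\bar\fb$.}
\end{equation}
Indeed, for a maximal torus normalising both $\bar\fb$ and $\bar\fq$, all the negative simple roots occur in $\bar\fq$.

Call the datum {\it admissible} if there is a finite Galois extension $E/F$, of ramification index dividing $D$, over which
$M$ splits, $x$ is hyperspecial for $G$, and $w$ takes its values in $\val(E^\times)$.

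Given $\eta=\Gamma+Z\in A(F)$, consider the closed convex set and the function
$$\BB_\eta=\{y\in\BB(M):Z\in\fm_{y,0}\},\qquad\Phi(y)=w_y(Y_1\wedge\dots\wedge Y_d).$$
Here $Y_1,\dots,Y_d$ is a fixed basis of $\fh$, and $w_y$ is the norm attached to $(\Gamma,y)$. On each apartment $\Phi$
is a minimum of affine functions, one for each non-zero Pl\"ucker coordinate of $\fh$. So $\Phi$ is concave and Lipschitz.

\begin{lemma}\label{exist}
Let $\eta\in A(F)$ be regular semisimple, of parameter $\Omega$. Then $\Phi$ attains its maximum on $\BB_\eta$ at
some point $x$ for which $(\Gamma,x)$ is admissible. Every such datum is generic.
\end{lemma}

\pf Let $T$ be the centraliser of $\eta$. We claim that $\fg=\fh\oplus\fb$ for {\it every} Borel subalgebra $\fb\supset\ft$
over $\bar F$. Let $\fb_0$ be as in (\ref{open}). Its nilradical $\fn_0$ maps isomorphically to the dual of $\fh$, so
every coset of $\fn_0$ meets $A$. As $\eta$ is regular, there is thus $g\in G(\bar F)$ with $\Ad(g)\fb=\fb_0$ and
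$\Ad(g)\eta\in A$. By stability $g\in HT$, and the claim follows.

So the Pl\"ucker coordinate of $\fh$ along the nilradical opposite to $\fb$ is non-zero. On the apartment of $T$ we get
$\Phi(y)\leq{\rm const}-\langle2\rho_\fb,y\rangle$ for every $\fb$. Hence $\Phi\to-\infty$ at infinity on $\BB(T)$.

The set $\BB_\eta$ contains $\BB(T)$. It stays within bounded distance of $\BB(T)$, because the orbit map
$M(F)/T(F)\to\fm$ of $Z$ is proper. So the maximum is attained. In an apartment meeting the set of maxima, this set is a compact polytope.
It is the solution set of a linear programme whose linear parts belong to a finite set depending only on the root datum, and whose
constants have bounded denominators. Its vertices therefore have bounded denominators, and we choose $D$ so that they are admissible.

Let $x$ be an admissible maximum, and suppose that the datum is not generic. Then the smallest parabolic subalgebra $\bar\fq$
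containing $\bar\fb$ and $\bar Z$ is proper. It is Galois-stable. Let $\nu$ be the sum of the coroots of its nilradical.
For small $s>0$, the point $x+s\nu$ of the building of $M$ over $E$ depends only on $\bar\fq$. So it is Galois-fixed.
It belongs to $\BB_\eta$, because $\bar Z\in\bar\fq$.

The derivative of $\Phi$ in this direction is the smallest $\nu$-weight occurring in the line
$\wedge^{\rm top}\bar\fn\otimes\wedge^{\rm top}\Lambda$. The first factor has weight $\langle2\rho_M,\nu\rangle>0$.
The second is fixed by $\bar N=\exp\bar\fn$, so all its weights are dominant and pair non-negatively with $\nu$.
The derivative is thus positive, which is a contradiction. \epf

The elements of $A(F)$ of parameter $\Omega$ form an open set. Regular semisimple elements are dense in $A(F)$, since
$A\to\fc$ is dominant. So a generic admissible datum exists as soon as that open set is non-empty.

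\section{Going up to the representations.}

In \S\S\ref{s1}--\ref{s3} we fix a generic admissible datum $(\Gamma,x)$, centred at $\eta\in A(F)$, with its field $E$ and
its pair $(K,\chi)$.

\subsection{From Kostant's slice to $A(F)$.}\label{s1}

\begin{lemma}\label{onto}
For every $F$-point $c$ of $\Omega$, the set $C(F)$ meets $A_c(F)$. Hence every element of $A(F)$ of parameter $\Omega$ is
$H(F)$-conjugate to an element of $C(F)$.
\end{lemma}

\pf We construct a Cauchy sequence $\eta_n\in C(F)$ with $\kappa(\eta_n)\equiv\kappa(c)$ modulo $\varpi_E^{n+1}$.

Let $k_E$ be the residue field of $E$. By (P3), the $k_E$-points of $\bar Z+\bar\fb$ lying over the reduction of $\kappa(c)$
form a Galois-stable $\bar N(k_E)$-torsor. It has a fixed point $\bar Z+\bar\delta$, by tame descent applied to the central series of
$\bar N$. By Lemma \ref{structure}(c) and tame descent, $\bar\delta$ lifts to an $F$-point $\delta$ of $\fh^\perp\cap L$.
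By Lemma \ref{conj} we may take $\eta_0=\eta+\delta$.

For $n\geq1$, centre the datum at $\eta_{n-1}=\Gamma+Z$. For $\delta\in\varpi_E^n(\fh^\perp\cap L)(E)$, Lemma \ref{conj} gives
$$\kappa(\eta_{n-1}+\delta)\equiv\kappa(\eta_{n-1})+dq_Z(\delta_\fm)\pmod{\varpi_E^{n+1}},$$
where $q:\fm\to\fm/\!/M$ is the quotient map. By (P3) the reduction of $dq_Z$ is surjective on $\bar\fb$. So the $\delta$ for which the left side is
congruent to $\kappa(c)$ form a Galois-stable coset of a lattice. This coset contains an $F$-point $\delta$, and we put
$\eta_n=\eta_{n-1}+\delta$.

The limit lies in $C(F)\cap A_c(F)$. The last assertion holds because $A_c$ is an $H$-torsor. \epf

\subsection{From one point of the building to another.}\label{s2}

\begin{lemma}\label{walk}
Let $x'$ be a rational point of $\BB_\eta$, and let $\theta'$ be the character of $(\Gamma,x')$. For every smooth $\pi$, the image
of $e_{\theta'}\pi$ in $\pi_H$ is contained in that of $e_\chi\pi$.
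\end{lemma}

\pf Write the segment from $x$ to $x'$ as $y(s)=x+s\nu$, for $0\leq s\leq1$. Here $\nu$ is a rational cocharacter of a split
torus of $M$. It grades $\fg$ by weight spaces $\fg[a]$, and $w_{y(s)}=w_x+sa$ on $\fg[a]$. For rational $s$, the datum
$(\Gamma,y(s))$ is centred at $\eta$, so Lemma \ref{structure} gives $\bar\fh_s=\bar\fn_s\oplus\Lambda_s$.

Identify the reductions for different $s$ by rescaling the weight spaces. The Pl\"ucker coordinates show that $\bar\fh_s$ is
constant between finitely many rational values of $s$. Just after a given $s$, it is spanned by the lowest weight components of the
elements of $\bar\fh_s$. Just before $s$, it is spanned by their highest weight components. The same holds for the summand $\bar\fn_s$.

We claim that
\begin{equation}\label{contains}
\bar\fm[<0]\subset\bar\fn_s\qquad\text{for }0<s\leq1.
\end{equation}
The element $Z$ stays integral along the segment, so at $s=0$ we have $\bar Z\in\bar\fm[\geq0]$. By (\ref{opposite}), $\bar\fn_0$ projects onto
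$\bar\fm[<0]$. If $\bar\fn_s$ projects onto $\bar\fm[<0]$, then taking lowest components gives the inclusion just after $s$.
If the inclusion holds just before $s$, then it holds at $s$, because passing to highest components preserves the dimension of the
intersection with $\bar\fm[<0]$. This proves the claim.

Let $U_s$ be the image in $\pi_H$ of the isotypic space attached to $(\Gamma,y(s))$. The lattice $\fj^+_s$ changes at only finitely
many rational $s$. For $s'$ close to $s$ we have $\fj_s^+\subset\fj_{s'}^+$, hence $U_{s'}\subset U_s$.

If $s'$ is just before $s$, then
$$\fj^+_{s'}=\fj^+_s+(\fm\cap\fj_s^0)[<0]+(\fv\cap\fj^0_s)[<0].$$
The second term lies in $\fk_s$, by (\ref{contains}) and \S\ref{norms}. The third lies in $\fj_s$. Lemma \ref{heis}, with
$\fk'=\fj^+_{s'}$, gives $U_{s'}=U_s$. So $U_s$ can only decrease as $s$ increases. Thus $U_1\subset U_0$, and $U_0$ is the image of
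$e_\chi\pi$ by Lemma \ref{heis}. \epf

\subsection{From $K$ to $H$.}\label{s3}

\begin{lemma}\label{intertwine}
If $h\in H(F)$ and $e_\chi he_\chi\neq0$, then $h\in K$.
\end{lemma}

\pf The character $\theta$ agrees with the conjugate of $\chi$ on $J^+\cap hKh^{-1}$. By duality there is $\delta\in\fk^*$
with $\Ad(h)(\eta+\delta)\in\Gamma+L$. By \S\ref{norms} the reduction of $\delta$ kills $\bar\fh$. Lemmas \ref{conj} and
\ref{structure}(c) give $j_1,j_2\in J$ and $Z_1,Z_2\in\fm_{x,0}$ with
$$\Ad(h)(\eta+\delta)=\Ad(j_1)(\Gamma+Z_1),\qquad\eta+\delta=\Ad(j_2)(\Gamma+Z_2),\qquad\bar Z_2\in\bar Z+\bar\fb.$$
By Lemma \ref{jordan}, $m=j_1^{-1}hj_2$ fixes $\Gamma$. So $m\in M(F)$ and $Z_1=\Ad(m)Z_2$.

Now work over $E$, which we may replace by an unramified extension. Write a Cartan decomposition $m=k_1tk_2$, with
$k_i\in M_{x,0}$ and $t=\nu(\varpi_E)$. Let $G$ act on $\fg\oplus E$, trivially on the second summand. The group
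$\hat J=M_{x,0}J$ preserves the lattice
$$\tilde L=\OF_E\,(\Gamma,1)\oplus L,$$
which is graded by $\nu$.

\medskip
{\it First case : $\nu$ is central in $G$.} Then $h$ fixes $x$, and it preserves $\tilde L$ and $C$. By stability $H$ meets the centre
of $G$ trivially, so $h$ lies in a compact subgroup of $H(F)$. The prime-to-$p$ part of $h$ has finite order and acts affinely on the
lattice coset $C$. It fixes the barycentre of an orbit, so it is trivial by stability.

Thus $h=\exp Y$, with $Y\in\fh$ topologically nilpotent. As $p$ is large, $Y$ preserves the lattices $\fg_{x,0}$ and $\tilde L$, as
$h$ does. The first fact gives $Y_\fm\in\fm_{x,0}$. The second gives $[Y,\Gamma]\in L$, that is $w(Y_\fv)\geq0$. Hence
$Y\in\fh\cap\fj^0$ and $h\in K$.

\medskip
{\it Second case : $\nu$ is not central in $G$.} We derive a contradiction. Let $\bar Q\subset\bar M$ be the parabolic subgroup with Lie
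algebra $\bar\fm[\geq0]$, and let $\bar U^-$ be the opposite unipotent radical. Since $\Ad(tk_2)Z_2$ is integral,
$\Ad(\bar k_2)\bar Z_2$ lies in $\bar\fm[\geq0]$. By (\ref{opposite}), $\bar Q\bar k_2\bar N$ is dense in $\bar M$.

We may therefore choose $\bar n\in\bar N$ with $\bar k_2\bar n\bar k_1\in\bar Q\bar U^-$. By Lemma \ref{structure}(a) it lifts to an element
$n\in\exp(\fh\cap\fj^0)\subset H(E)\cap\hat J$. Then $\gamma=hn\in H(E)$ is $\hat J$-conjugate to $tg$, where
$$g=k_2j_2^{-1}nj_1k_1\in\hat J$$
has image $\bar k_2\bar n\bar k_1$ in $\bar M$.

Modulo $J^+$, every element of $J$ has the form $\exp(X_+)\exp(X_-)$, with $X_+$ of weights $\geq0$ and $X_-$ of weights $<0$.
Also $J^+$ acts trivially on $\tilde L/\varpi_E\tilde L$. So $g$ acts on this space as a product $g_+g_-$, where $g_+$ does not lower
weights and $g_-$ does not raise them. Hence, for each $a$, the principal minor of $g$ on $\tilde L[\leq a]$ is a unit.

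Let $i$ be the rank of $\tilde L[\leq a]$. A suitable multiple of $\wedge^i(tg)$ is integral, and its reduction has rank one and non-zero
trace. So $\wedge^i(tg)$ has a simple dominant eigenvalue, with an integral spectral projector. It follows that the eigenvalues of $tg$ have the
same valuations as those of $t$, and that $\tilde L$ is the direct sum of its intersections with the slope subspaces of $tg$.
(This is the linear case of the Hodge--Newton decomposition \cite{Ka}.) The same is then true of $\gamma$.

Let $\eta^0$ be the component of $\eta$ of slope zero for $\gamma$. Then $(\eta^0,1)\in\tilde L$, that is $\eta^0\in\Gamma+L$.
The semisimple part of $\gamma$ lies in a torus of $H$. So, up to a positive factor, the slopes are the weights of a cocharacter $\lambda$ of $H$.
It is non-trivial because $\nu$ is not central.

Now $\eta^0$ is the constant term of the Laurent polynomial $\Ad(\lambda(z))\eta$, which takes its values in $A$. So $\eta^0$ is a point of $A$
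of parameter $\Omega$ fixed by $\lambda$. This contradicts stability. \epf

\subsection{Proof of Theorem \ref{main}.}

Let $\pi\in\Rep_\Omega$. It is spanned by the spaces $e_{\theta'}\pi$ attached to the data $(\Gamma',x')$ of parameter $\Omega$.
Such a space has zero image in $\pi_H$ unless $\Gamma'+L'$ meets $A(F)$. This settles the first case.

In the second case, fix a generic admissible datum by Lemma \ref{exist}, with its pair $(K,\chi)$. Assertion (ii) is Lemma \ref{intertwine}.
For (i) we must show that the natural map $e_\chi\pi\to\pi_H$ is bijective.

\medskip
{\it Surjectivity.} Let $\eta'$ be an $F$-point of $A\cap(\Gamma'+L')$. Conjugating $(\Gamma',x')$ by $H(F)$ does not change the image of
$e_{\theta'}\pi$. So by Lemma \ref{onto} we may assume that $\eta'\in C$. Centre both data at $\eta'$. By Lemma \ref{jordan} they now have the
same group $M$, and $\Gamma'-\Gamma$ is bounded and central in $\fm$. So $\theta'$ is the character of $(\Gamma,x')$, and
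$x'\in\BB_{\eta'}$. We conclude by Lemma \ref{walk}.

\medskip
{\it Injectivity.} Let $R$ be the $\Omega$-part of the left regular representation $C_c^\infty(G(F))$. For $\varphi\in R$, the integral
$$I(\varphi)=\int_{H(F)}\psi_H(h)^{-1}\,h\varphi\,dh,$$
taken for a right Haar measure, is a function on $G(F)$. It depends only on the image of $\varphi$ in $R_H$. If $\varphi\in e_\chi R$, then
Lemma \ref{intertwine} gives $e_\chi I(\varphi)={\rm vol}(H(F)\cap K)\varphi$. So the map is injective, hence bijective, for $\pi=R$.

Both functors $\pi\mapsto e_\chi\pi$ and $\pi\mapsto\pi_H$ are right exact and commute with direct sums. Every object of $\Rep_\Omega$ is the
cokernel of a map between direct sums of copies of $R$. Hence the map is always bijective.

\medskip
{\it Pure inner forms.} Fix an $F$-point $c$ of $\Omega$. By Lemma \ref{onto}, a pure inner form falls in the second case if and only if the
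corresponding twist of $A_c$ has an $F$-point. This happens for exactly one class in $H^1(F,H)$, namely that of the torsor $A_c$. \epf

\subsection{Proof of Theorem \ref{explicit}.}

The sum $2\rho_M^\vee$ of the positive coroots of $M$ defines an integral $F$-point of $\fm/\!/M$. The roots of $M$ take unit values on it.
Lemma \ref{onto}, applied to the image of $\Gamma+2\rho_M^\vee$ in $\fc$, provides an element $\eta$ as in the statement.

Take any such $\eta=\Gamma+Z$, with centraliser $T$. The element $-\sigma\eta$ lies in $A(F)$ and has the same image as $\eta$ in $\fc$. By stability
there is a unique modification of $\sigma$ for which $\sigma\eta=-\eta$. Then $\sigma$ acts on $\ft$ as $-u$, for some $u\in W_G$ fixing $\eta$.
So $u=1$.

Thus $\sigma$ acts on the apartment of $T$, over a splitting field, as a point reflection. Its centre $x$ is Galois-fixed. It is the midpoint of
two hyperspecial points, so $(\Gamma,x)$ is admissible.

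At every rational point $y\in\BB_\eta$ the reduction of $Z$ is regular semisimple. So $T$ extends to a maximal torus of the reductive model of $M$
defined by $y$ over a finite extension. It follows that $\BB_\eta=\BB(T)$.

The automorphism $\sigma$ preserves $\fh$ and the spaces $\fg^{(r)}$. Hence $\Phi\circ\sigma-\Phi$ is constant, and it vanishes at $x$. A concave function
symmetric about $x$ is maximal at $x$. By Lemma \ref{exist} the datum is generic, so the proof of Theorem \ref{main} applies to it. \epf

\subsection{Proof of Theorem \ref{ggp}.}\label{examples}

We check stability and exhibit $\sigma$ in each case. The assertion on $e_\chi\pi$ then follows from Theorem \ref{main} and from the multiplicity
one theorems of \cite{AGRS}, \cite{Wa} and \cite{P}.

\subsubsection{The case of classical groups.}

Let $V=W\oplus\langle e\rangle$ be the underlying spaces. Use the trace form on the first factor and its negative on the second. Then $A$ is the
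set of pairs $(X,X_W)$, where $X_W$ is the compression of $X$ to $W$. By \cite[\S14]{NV}, the fibre $A_c$ is an $H$-torsor whenever
$\lambda_i\neq\mu_j$ for all $i,j$. So $\Omega$ is stable.

For general linear groups take for $\sigma$ the inverse transpose. For unitary groups take coordinatewise conjugation in an orthogonal basis
adapted to $W$. For orthogonal groups take conjugation by an element of ${\rm O}(W)$ of suitable determinant.

Here is the outcome for unitary groups relative to a quadratic field extension $F'/F$. For $f\in F'[t]$ put $f^\dagger(t)=\bar f(-t)$.
Represent $\Omega$ by monic polynomials $P=\pm P^\dagger$ and $Q=\pm Q^\dagger$, with roots $\lambda_i$ and $\mu_j$. Choose them so that the roots of each are at
mutual distance at least $1$. Put
$$V=F'[t]/(P),\qquad(f,g)=\sum{\rm Res}\,\frac{fg^\dagger Q}{P}\,dt,\qquad e=1,\qquad W=e^\perp,$$
and let $X$ be multiplication by $t$. By Cramer's rule $X_W$ has characteristic polynomial $Q$. So $(V,W)$ is the selected pure inner form, and
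we may take $\eta=(X,X_W)$. The normalised $\sigma$ is conjugation by $f\mapsto f^\dagger$.

Let $b$ be the component of $Xe$ in $W$. The Schur complement formula gives $(g(X_W)b,b)=\pm\sum{\rm Res}\,(gP/Q)\,dt$. So the norms
$$\|f\|_V=\max_i|f(\lambda_i)|\,\Bigl|\frac{Q(\lambda_i)}{P'(\lambda_i)}\Bigr|^{1/2},\qquad
\|g(X_W)b\|_W=\max_j|g(\mu_j)|\,\Bigl|\frac{P(\mu_j)}{Q'(\mu_j)}\Bigr|^{1/2}$$
are self-dual. They are also $\dagger$-invariant and diagonal in the eigenbases. Together they form the point $x$.

\subsubsection{The case of trilinear forms.}

Here $A=\{(\eta_1,\eta_2,\eta_3)\in B^3:\eta_1+\eta_2+\eta_3=0\}$. Fixing the eigenvalues fixes the traces, and also the Gram matrix of the traceless
parts of $\eta_1$ and $\eta_2$. Up to a constant, the square of its determinant is the product of the eight sums in the statement. When this is
non-zero, $H={\rm SO}_3$ acts simply transitively on the fibre, by Witt's theorem. So $\Omega$ is stable.

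The selected algebra $B$ is the one containing such a triple. Take $\sigma(g)=g/{\rm Nrd}(g)$ on each factor. It is normalised by composing with
conjugation by $\eta_1\eta_2-\eta_2\eta_1$. So the $i$-th coordinate of $x$ is the point of the building of $F[\eta_i]^\times$ fixed by this commutator.

\subsubsection{Pure tensors.}

The lattices $\fj^+$, $\fj$ and $\fk\cap\fm$ are sums of lattices coming from the factors of $G$. For the last one, this holds because $\bar\fn$ is the
nilradical of a Borel subalgebra. The lattice $\fk\cap\fm$ acts nilpotently on each factor of the symplectic space $\fj/\fj^+$. By Engel's theorem it
therefore preserves a Lagrangian in each factor.

Let $\fk'$ be the sum of $\fk\cap\fm$ and of the preimages of these Lagrangians. Then $K'=\exp\fk'$ is a product of subgroups coming from the factors,
and $\psi_\eta$ is a character of $K'$. By Lemma \ref{heis}, $e'\pi$ surjects onto $\pi_H$. The computation in that lemma, with $K$ and $K'$ exchanged,
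shows that $e_\chi$ is injective on $e'\pi$.

So $e'\pi$ is non-zero exactly when $\pi$ is distinguished, and it is then a line spanned by a test vector. It is the tensor product of
isotypic subspaces of the factors of $\pi$, so this vector is a pure tensor. \epf

\end{document}
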